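\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\CH}{CH}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\KK}{\mathsf K}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newenvironment{recalled}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

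\title{Four Gorenstein links to a complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be a Cohen--Macaulay ideal of height $c\ge3$ in a regular local ring that contains a field or is unramified. We prove that $I$ is joined to a complete intersection by at most four Gorenstein links if $c\ge4$, and by at most six if $c=3$. In particular, the glicci conjecture holds for these rings. The same bounds hold for all zero-dimensional ideals, and for all glicci ideals, of an arbitrary Gorenstein local ring. In every height $c\ge 3$ we exhibit ideals that need at least three links.
\end{abstract}

\maketitle

\section{Introduction}

Two proper ideals $I,J$ of a Gorenstein local ring $(S,\m)$ are \emph{Gorenstein linked}, written $I\sim_GJ$, when $K:I=J$ and $K:J=I$ for some Gorenstein ideal $K$. This extension of the linkage of Peskine and Szpiro \cite{PS} is due to Schenzel \cite{Sch}. We denote by $\ell(I)$ the least number of Gorenstein links that join $I$ to a complete intersection. The ideal is \emph{glicci} when $\ell(I)<\infty$. Glicci ideals are Cohen--Macaulay. The converse was asked for projective space in \cite{KMMNP}, and its local form reads as follows.

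\begin{conjecture}[{see \cite[Conjecture 1.1]{So}}]\label{conj}
Every Cohen--Macaulay ideal of positive height in a regular local ring is glicci.
\end{conjecture}

Heights one and two are classical \cite{PS}. Casanellas, Drozd and Hartshorne \cite{CDH} treated Gorenstein ideals, and Huneke and Ulrich \cite{HU} treated Artinian monomial ideals. Migliore and Nagel \cite{MN} showed that a generically Gorenstein Cohen--Macaulay ideal becomes glicci in an ambient space of one more dimension.

The closest earlier work is that of Somasundaram \cite{So}, who assumes an infinite residue field. From a theorem on doubly layered modules he deduces that $\m$-primary ideals are glicci when $\dim S\ge2$. He also proves the conjecture in polynomial and power series rings when $\dim S/I\le2$, and for monomial ideals in polynomial rings. These proofs remove one layer of a filtration at a time, so their length depends on the ideal.

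We remove the restriction on $\dim S/I$, and we bound the number of links by a small absolute constant. In Section~2 we define a group $\KK^c(S)$: the Grothendieck group of Cohen--Macaulay modules of codimension $c$, modulo the modules that carry a perfect symmetric form. Our main theorem is proved in Section~4.

\begin{recalled}{main}
Let $S$ be a Gorenstein local ring and $I$ a Cohen--Macaulay ideal of height $c\ge3$. Then $I$ is glicci if and only if $[S/I]=0$ in $\KK^c(S)$. In that case $\ell(I)\le4$ if $c\ge4$, and $\ell(I)\le6$ if $c=3$.
\end{recalled}

In Section~5 we check that the class vanishes in the cases of main interest.

\begin{recalled}{appl}
Let $I$ be a Cohen--Macaulay ideal of height $c\ge3$ in a Gorenstein local ring $S$. Assume one of the following:
\begin{enumerate}
\item[(a)] $I$ is $\m$-primary;
\item[(b)] $S$ is regular and $\CH^i(S)=0$ for all $i>0$, which holds if $S$ contains a field or is unramified;
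\item[(c)] $S$ is regular and excellent, and $\dim S/I=1$.
\end{enumerate}
Then $\ell(I)\le4$ if $c\ge4$, and $\ell(I)\le6$ if $c=3$.
\end{recalled}

Thus Conjecture~\ref{conj} holds for the rings in (b), with any residue field. No uniform bound exists in height two, where a link in a regular ring changes the number of generators by at most one. Section~6 shows that the constant four is within one of the best possible.

\begin{recalled}{lower}
Let $(S,\m)$ be a regular local ring of dimension $c\ge3$. Then $\ell(\m^d)\ge3$ for all $d\ge c+2$.
\end{recalled}

We have not been able to decide between three and four. Our links are also not homogeneous in general, so the theorems apply to a homogeneous ideal only after localizing. Section~7 records these questions.

The proof works with links between submodules of a free module $S^r$. This is a symmetric variant of Nagel's liaison of modules \cite{Na}. Section~3 develops one construction, which adds a correction term to the dual generator of a Gorenstein ideal, in the spirit of the connected sums of \cite{AAM}. We use it twice. It first compresses a module with any number of generators into rank at most three. It then turns links in rank $r\le c-1$ into links of ideals.

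\subsection{Notation and conventions}
\begin{itemize}
\item[(i)] $(S,\m,k)$ is a Gorenstein local ring, and $c$ is an integer with $3\le c\le\dim S$.
\item[(ii)] An ideal $I$ is Cohen--Macaulay or Gorenstein if $S/I$ is. Such ideals, and complete intersections, are proper and of height $c$ unless another height is stated.
\item[(iii)] $\cC$ is the category of finitely generated $S$-modules that are zero or Cohen--Macaulay of dimension $\dim S-c$. It is closed under extensions and under kernels of surjections.
\end{itemize}

\section{Preliminaries}

\subsection{Symmetric modules}
Let $E^\bullet$ be a minimal injective resolution of $S$, and set $Z=\ker(E^c\to E^{c+1})$. The associated primes of $E^i$ have height $i$. Hence the annihilator of any finite subset of $Z$ has height at least $c$, and
\[
M^\vee:=\Hom_S(M,Z)=\Ext^c_S(M,S)\qquad\text{for }M\in\cC.
\]
For an ideal $B$ put $Z[B]=(0:_ZB)$. If $B$ is Cohen--Macaulay, then $Z[B]=(S/B)^\vee$ is the canonical module of $S/B$. If a complete intersection $\fa$ kills $M$, then $Z[\fa]\cong S/\fa$, and $M^\vee$ is the usual dual of a maximal Cohen--Macaulay module over the Gorenstein ring $S/\fa$. So $(-)^\vee$ is exact on $\cC$, it preserves $\cC$, and evaluation gives $M\cong M^{\vee\vee}$.

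A \emph{form} is a symmetric $S$-bilinear form with values in $Z$. A module $G\in\cC$ is \emph{symmetric} if it has a form that induces an isomorphism $G\to G^\vee$. Direct sums of symmetric modules are symmetric. So is $M\oplus M^\vee$ for every $M\in\cC$, with $\langle(m,f),(m',f')\rangle=f(m')+f'(m)$. A nonzero cyclic module $S/K$ is symmetric exactly when $K$ is Gorenstein.

\begin{lem}\label{image}
Let $G$ be symmetric, and let $\varepsilon$ be a self-adjoint endomorphism with $G/\varepsilon G\in\cC$. Then $(\varepsilon G)^\perp=\ker\varepsilon$, and $\varepsilon G$ is symmetric for the form $(\varepsilon x,\varepsilon y)\mapsto\langle\varepsilon x,y\rangle$.
\end{lem}

\begin{proof}
The first claim follows from self-adjointness and nondegeneracy. We have $\varepsilon G\in\cC$, and the surjection $G\cong G^\vee\to(\varepsilon G)^\vee$ has kernel $\ker\varepsilon$. It induces the required isomorphism $\varepsilon G\to(\varepsilon G)^\vee$.
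\end{proof}

\subsection{Linkage of submodules}

\begin{defi}
Let $L$ be a finite free module, and let $U,U'$ be submodules with $L/U,\,L/U'\in\cC$. A form $b$ on $L$ \emph{links} $U$ and $U'$ if $b(U,U')=0$ and the induced maps
\[
U\to(L/U')^\vee,\qquad U'\to(L/U)^\vee
\]
are surjective. We then write $U\sim U'$.
\end{defi}

A form on $S$ is given by an element $F\in Z$. It links $B$ and $B'$ exactly when $BF=Z[B']$ and $B'F=Z[B]$.

\begin{lem}\label{links}
\begin{enumerate}
\item[(a)] If $b$ links $U$ and $U'$, then $U=U'^\perp$ and $U'=U^\perp$. In particular, both contain $\fa L$ whenever $\fa b=0$.
\item[(b)] Let $\rho:L\to G$ be a surjection onto a symmetric module, and let $N\subseteq G$ satisfy $G/N\in\cC$. The pulled-back form links $\rho^{-1}(N)$ and $\rho^{-1}(N^\perp)$.
\item[(c)] If $F\in Z$ links proper ideals $B$ and $B'$, then $K=\ann F$ is Gorenstein, $Z[K]=SF$, and $B\sim_GB'$ by $K$.
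\end{enumerate}
\end{lem}

\begin{proof}
(a) If $b(x,U')=0$, then every element of $(L/U)^\vee$ vanishes on $x$, so $x\in U$. The other equality is symmetric.

(b) Dualizing $0\to N\to G\to G/N\to0$ gives $N^\perp\cong(G/N)^\vee$ and $G/N^\perp\cong N^\vee$. Dualizing the latter gives $N\cong(G/N^\perp)^\vee$. All these maps are induced by the form.

(c) By (a) we have $K\subseteq B\cap B'$, $K:B=B'$ and $K:B'=B$. Multiplication by $F$ identifies $B'/K$ with $(S/B)^\vee$, so $S/K\in\cC$. Dualizing $0\to B'/K\to S/K\to S/B'\to0$ gives
\[
0\to BF\to Z[K]\to S/B\to0,
\]
in which $F$ maps to $1$. Hence the canonical module $Z[K]$ is generated by $F$.
\end{proof}

Conversely, let $K\subsetneq B$ with $K$ Gorenstein and $B$ Cohen--Macaulay. By (b), a generator of $Z[K]$ links $B$ and $B'=K:B$. Thus $B\sim_GB'$ and
\begin{equation}\label{canon}
B/K\cong(S/B')^\vee .
\end{equation}

\subsection{A Grothendieck group}
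Let $\KK^c(S)$ be the quotient of $K_0(\cC)$ by the classes of all symmetric modules. In this group $[M^\vee]=-[M]$. By \eqref{canon}, linked Cohen--Macaulay ideals satisfy $[S/B]=[S/B']$. Therefore $[S/I]=0$ whenever $I$ is glicci.

The next lemma adapts Heller's criterion for vanishing in a Grothendieck group \cite{He}.

\begin{lem}\label{heller}
Let $A\in\cC$ have class zero in $\KK^c(S)$. There are symmetric modules $G_1,H_1$ and a self-adjoint endomorphism $\varepsilon$ of $G_1$ such that $\varepsilon^2=0$ and $G_1/\varepsilon G_1\cong A\oplus H_1$.
\end{lem}

\begin{proof}
Call $M,M'\in\cC$ equivalent if $M\oplus H\cong M'\oplus H'$ for some symmetric $H,H'$. The equivalence classes form a group $\Gamma$ under direct sum, in which $M^\vee$ is inverse to $M$. Let $\Delta\subseteq\Gamma$ consist of the classes of $X\oplus W^\vee\oplus V^\vee$, where
\[
0\to W\to X\xrightarrow{\,p\,}V\to0
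\]
runs over the exact sequences in $\cC$. Exact sequences can be added and dualized, so $\Delta$ is a subgroup. There is an evident homomorphism $\KK^c(S)\to\Gamma/\Delta$, and so the class of $A$ lies in $\Delta$. This means that
\[
A\oplus H_1\cong X\oplus W^\vee\oplus V^\vee\oplus H'
\]
for one such sequence and some symmetric $H_1,H'$. Set
\[
G_1=(X\oplus X^\vee)\oplus(V\oplus V^\vee)\oplus H',\qquad
\varepsilon(x,f,v,h,a)=(0,\,h\circ p,\,p(x),\,0,\,0).
\]
Then $\varepsilon^2=0$, and the cokernel of $\varepsilon$ is $X\oplus W^\vee\oplus V^\vee\oplus H'$. The pairing $\langle\varepsilon\,\cdot,\cdot\rangle$ is $h(px')+h'(px)$, which is symmetric.
\end{proof}

\section{From links of submodules to links of ideals}

\subsection{Frames}
In this section $\fa$ is a complete intersection, and $\fd$ is generated by part of a regular sequence that generates $\fa$.

\begin{defi}\label{frame}
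A \emph{frame of size $q$} is a Cohen--Macaulay ideal $\fq\supseteq\fd$ with a surjection $\xi:\fq\to(S/\fa)^q$ that vanishes on $\fd$ and has the following property. For every linear map $\lambda:(S/\fa)^q\to Z$ and every form $\beta$ on $(S/\fa)^q$, there are $\lambda^\circ,\beta^\circ\in Z[\fd]$ with
\[
u\lambda^\circ=\lambda(\xi u),\qquad uv\beta^\circ=\beta(\xi u,\xi v)\qquad\text{for all }u,v\in\fq .
\]
For $\delta\in\fd$, a \emph{$\delta$-base} of the frame is a Gorenstein ideal $K$, with a generator $F$ of $Z[K]$, such that
\[
K+(\delta)=\fq,\qquad K^\flat:=K:\delta\subseteq\fq .
\]
\end{defi}

For a $\delta$-base, $\xi$ maps $K$ onto $(S/\fa)^q$, and $F$ links $\fq$ and $K^\flat$. Each of these two ideals $B$ equals $K+(B\cap\delta S)$. Hence
\begin{equation}\label{base}
Z[K^\flat]=S\delta F,\qquad Z[\fq]=(K^\flat\cap\delta S)F .
\end{equation}
In particular $K^\flat$ is Gorenstein.

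\begin{lem}\label{divide}
Write $\fa=\fd+(x_1,\dots,x_r)$, where the $x_i$ are the remaining terms of the regular sequence. Let $\nu$ be a monomial of degree $e$ in the $x_i$, and let $\zeta\in Z[\fa]$. There is $\zeta'\in Z[\fd]$ such that $\nu\zeta'=\zeta$ and every other monomial of degree $e$ kills $\zeta'$.
\end{lem}

\begin{proof}
Let $\fa'=\fd+(x_1^{e+1},\dots,x_r^{e+1})$ and $X=x_1\cdots x_r$, and let $\eta$ generate $Z[\fa']$. Since $\fa':\fa=\fa'+(X^e)$, we have $\zeta=sX^e\eta$ for some $s\in S$. Take $\zeta'=s(X^e/\nu)\eta$. Any other monomial of degree $e$ has a larger exponent than $\nu$ in some $x_i$, so it kills $\zeta'$.
\end{proof}

\begin{ex}\label{ciframe}
Let $C=(y_0,\dots,y_{c-1})$ be a complete intersection and let $1\le r\le c-1$. Take $\fq=\fa=C$ and $\fd=(y_0,y_{r+1},\dots,y_{c-1})$, and let $\xi(y_i)=e_i$ for $1\le i\le r$. By Lemma~\ref{divide} this is a frame of size $r$. The ideal $K=(y_0^2,y_1,\dots,y_{c-1})$ is a $y_0$-base, with $K^\flat=C$.
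\end{ex}

Frames of any size can be built from two elements of the regular sequence. The bases below use two familiar devices: lifting a monomial ideal \cite{Ha}, and taking a twisted canonical divisor \cite{KMMNP}.

\begin{prop}\label{bigframe}
Let $\fa=(d_1,\dots,d_{c-2},x,y)$ and $\fd=(d_1,\dots,d_{c-2})$, and let $q\ge2$. There is a frame of size $q$ which, for each $l$, has a $d_l$-base containing all $d_j$ with $j\ne l$.
\end{prop}

\begin{proof}
\textbf{1. The frame.}
Put $n_i=2^{i-1}-1$ for $1\le i\le q$, and set $n=n_q$ and $m_a=n_{a+1}-n_a$. Let
\[
w_i=x^{n_i}y^{n-n_i},\qquad \fq=\fd+(w_1,\dots,w_q).
\]
Up to sign, the $w_i$ are the maximal minors of the matrix with columns $x^{m_a}e_a-y^{m_a}e_{a+1}$, for $1\le a<q$. They include $x^n$ and $y^n$, so $\fq/\fd$ has grade two in $S/\fd$. By the Hilbert--Burch theorem, $\fq$ is Cohen--Macaulay and this matrix presents $\fq/\fd$. Its entries lie in $\fa$, so $\xi(w_i)=e_i$ is well defined.

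The $w_i$ are distinct monomials of degree $n$, and the $w_iw_j$ with $i\le j$ are distinct monomials of degree $2n$. Sums of elements given by Lemma~\ref{divide} therefore provide $\lambda^\circ$ and $\beta^\circ$.

\smallskip\noindent\textbf{2. The bases.}
Let $\delta=d_l$ and $S'=S/(d_j:j\ne l)$. In the matrix above, replace $x^{m_a}$ by $X_a=(x-\delta^a)^{m_a}$ and $y^{m_a}$ by $Y_a=(y-\delta^a)^{m_a}$. The new maximal minors generate
\[
\fb=\Bigl(\,\prod_{a<i}X_a\prod_{a\ge i}Y_a\ :\ 1\le i\le q\Bigr)\subseteq S'.
\]
The ideal $\fb+(\delta)=\fq S'$ has height three. Hence $\fb$ is perfect of height two, the ring $O=S'/\fb$ is Cohen--Macaulay, and $\delta$ is regular on $O$.

A minimal prime of $\fb$ does not contain $\delta$. For $a<a'$, the difference $\delta^a-\delta^{a'}$ is a unit times $\delta^a$. So such a prime contains exactly one $X_a$ and exactly one $Y_b$, and these two elements generate $\fb$ locally there. Thus $O$ is generically Gorenstein.

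By \cite[Proposition 3.3.18]{BH}, the canonical module of $O$ is isomorphic to an ideal $\omega$, and any proper ideal isomorphic to $\omega$ has height one and a Gorenstein quotient. Let $K$ be the preimage of $\delta^2\omega$ in $S$. Then $K$ is Gorenstein and $K+(\delta)=\fq$. The ideal $K:\delta$ is the preimage of $\delta\omega$, so it lies in $\fq$.
\end{proof}

\subsection{Inserting a form into a base}

\begin{thm}\label{insert}
Let $(\fq,\xi)$ be a frame of size $q$ with a $\delta$-base $(K,F)$. Let $L=L_0\oplus S^q$ be a finite free module, and let $b$ be a form on $L$ with $\fa b=0$ that links $U$ and $U'$. Let $\rho:L_0\oplus\fq\to L/\fa L$ be induced by $\mathrm{id}\oplus\xi$. Then
\[
\widetilde U=\rho^{-1}(U/\fa L)\qquad\text{and}\qquad
\widetilde U'=\rho^{-1}(U'/\fa L)\cap(L_0\oplus K^\flat)
\]
are linked in $L_0\oplus S$. If $L_0=0$, they are linked by $F+b^\circ$.
\end{thm}

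\begin{proof}
Write $\widetilde L=L_0\oplus Se$. Define a form $\tilde b$ on $\widetilde L$ as follows. It agrees with $b$ on $L_0$, and
\[
\tilde b(f,e)=\bigl(b(f,\cdot)|_{S^q}\bigr)^\circ,\qquad
\tilde b(e,e)=F+\bigl(b|_{S^q}\bigr)^\circ ,
\]
where $f$ runs over a basis of $L_0$. For $x=(u,v)$ and $x'=(u',v')$ in $L_0\oplus\fq$, Definition~\ref{frame} gives
\begin{equation}\label{formula}
\tilde b(x,x')=b(\rho x,\rho x')+vv'F .
\end{equation}

Put $B=\fq$ and $B'=K^\flat$. The rest of the argument is symmetric in $(U,B)$ and $(U',B')$. Since $K\subseteq B'$, the map $\rho$ sends $L_0\oplus B'$ onto $L/\fa L$. Thus $(L_0\oplus B')/\widetilde U'\cong L/U'$, and there is an exact sequence
\[
0\to L/U'\to\widetilde L/\widetilde U'\to S/B'\to0 .
\]
Its middle term lies in $\cC$, and its dual is
\[
0\to Z[B']\to(\widetilde L/\widetilde U')^\vee\to(L/U')^\vee\to0 .
\]
Because $BB'F=0$, formula \eqref{formula} gives $\tilde b(\widetilde U,\widetilde U')=0$. It also shows that $x\in\widetilde U$ maps to $b(\rho x,\cdot)$ in $(L/U')^\vee$. As $\rho(\widetilde U)=U/\fa L$, these images fill $(L/U')^\vee$.

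Finally, let $v\in B\cap\delta S$. Then $(0,v)\in\widetilde U$, and $v$ kills $Z[\fd]$. So $(0,v)$ gives the functional $(u',s)\mapsto svF$. By \eqref{base}, these functionals fill $Z[B']$. Hence $\widetilde U\to(\widetilde L/\widetilde U')^\vee$ is surjective.
\end{proof}

\begin{cor}\label{rankone}
Keep the frame and the base. Let $\pi:(S/\fa)^q\to G$ be a surjection onto a symmetric module, and let $\beta$ be the pulled-back form. Put $T=F+\beta^\circ$. Then $P=\ann T$ is Gorenstein, and
\[
Z[P]=ST,\qquad P+(\delta)=\ker(\pi\xi),\qquad P:\delta=K^\flat .
\]
\end{cor}

\begin{proof}
By Lemma~\ref{links}(b), $\beta$ links $\ker(S^q\to G)$ and $S^q$. Hence $T$ links $\ker(\pi\xi)$ and $K^\flat$, and Lemma~\ref{links}(c) applies. The last two equalities follow from $\delta T=\delta F$ and $\ker(\pi\xi)\,T=Z[K^\flat]=S\delta T$.
\end{proof}

\begin{cor}\label{reduce}
Let $U_0\sim U_1\sim\dots\sim U_n=S^r$ be links in $S^r$, where $1\le r\le c-1$. Let $C=(x_1,\dots,x_c)$ be a complete intersection that kills the linking forms. Then the ideal
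\[
\{u_1x_1+\dots+u_rx_r:u\in U_0\}+(x_{r+1},\dots,x_c)
\]
is joined to $C$ by $n$ Gorenstein links.
\end{cor}

\begin{proof}
Use the frame and base of Example~\ref{ciframe}, with $x_c$ in the role of $y_0$. Here $\fq=K^\flat=C$. By Theorem~\ref{insert} and Lemma~\ref{links}(c), consecutive ideals $\xi^{-1}(U_i/CS^r)$ are Gorenstein linked. The first is the displayed ideal, and the last is $C$.
\end{proof}

The next corollary supplies the first two links of every chain. It is a variant of the Gorenstein double link of \cite{KMMNP} and \cite[Proposition 4.1]{HU}.

\begin{cor}\label{start}
Let $I$ be a Cohen--Macaulay ideal and $P$ a Gorenstein ideal. Let $t\in\m$ be such that $P+(t)$ is Cohen--Macaulay of height $c$. Let $z,y_1,\dots,y_{c-1}$ be a regular sequence in $P\cap\m I$ with $z\in tI$. Then two Gorenstein links join $I$ to
\[
J=tI+y_1P+(y_2,\dots,y_{c-1}).
\]
\end{cor}

\begin{proof}
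Let $C=(z,y_1,\dots,y_{c-1})$. Apply Corollary~\ref{rankone} to $G=S/P$, using Example~\ref{ciframe} with $y_0=z$ and $r=1$. We obtain a Gorenstein ideal $\widehat P$ with
\[
\widehat P+(z)=y_1P+(z,y_2,\dots,y_{c-1}),\qquad \widehat P:z=C .
\]
Since $z\in tI$, it follows that
\[
\widehat P+tI=J,\qquad \widehat P+(t)=y_1P+(t,y_2,\dots,y_{c-1}).
\]
The ideal $C'=(t,y_1,\dots,y_{c-1})$ is a complete intersection contained in $P+(t)$. So there is a surjection $C'\to S/(P+(t))$ that sends $y_1$ to $1$ and the other generators to $0$. Its kernel is $\widehat P+(t)$, which is therefore Cohen--Macaulay.

Set $K=\widehat P:t$. Then $K\subseteq C\subseteq\m I$. By Lemma~\ref{image}, applied to multiplication by $t$ on $S/\widehat P$, the ideal $K$ is Gorenstein. Since $J:t=I+K=I$, the sequence
\[
0\to S/I\xrightarrow{\,t\,}S/J\to S/(\widehat P+(t))\to0
\]
is exact, and $J$ is Cohen--Macaulay. Multiplication by $t$ gives an isomorphism of nonzero modules $I/K\cong J/\widehat P$. Comparing annihilators, we find $K:I=\widehat P:J$. This ideal is linked to both $I$ and $J$.
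\end{proof}

\section{A uniform bound on the number of links}

\begin{thm}\label{main}
Let $S$ be a Gorenstein local ring and $I$ a Cohen--Macaulay ideal of height $c\ge3$. Then $I$ is glicci if and only if $[S/I]=0$ in $\KK^c(S)$. In that case $\ell(I)\le4$ if $c\ge4$, and $\ell(I)\le6$ if $c=3$.
\end{thm}

We saw in Section~2 that glicci ideals have class zero. So assume that $A=S/I$ has class zero. The following data are used in both cases.

Take $G_1,H_1,\varepsilon$ from Lemma~\ref{heller}. Form the symmetric module $G=(A\oplus A^\vee)\oplus G_1$, and extend $\varepsilon$ by zero. Let $g$ be the element $1$ of the first summand $A$, and let $N=A^\vee\oplus G_1$. Then
\[
G=Sg\oplus N,\qquad \ann g=I,\qquad \varepsilon g=0,\qquad \langle g,g\rangle=0,\qquad \varepsilon G=\varepsilon N\subseteq N .
\]
The module $H=N/\varepsilon G\cong A^\vee\oplus A\oplus H_1$ is symmetric. By Lemma~\ref{image}, so is $\varepsilon G$.

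Choose a complete intersection $\fa=(d_1,\dots,d_{c-2},x,y)$ that kills $G$, and a surjection
\[
(\pi,\pi'):(S/\fa)^q\to N\oplus A^\vee,\qquad q\ge2 .
\]
The component $\pi'$ is needed only in height three. Let $(\fq,\xi)$ be the frame of Proposition~\ref{bigframe}, and let $\sigma=\pi\xi:\fq\to N$. Put
\[
\fp=\sigma^{-1}(\varepsilon G),\qquad \fr=\ker(\varepsilon\sigma).
\]
Then $\fp\subseteq\fr$, because $\varepsilon^2=0$. Also $\fq/\fp\cong H$, so $\fp$ is Cohen--Macaulay. The frame provides $\lambda,\beta,\gamma\in Z[\fd]$ such that, for $u,v\in\fq$,
\begin{equation}\label{gram}
u\lambda=\langle g,\sigma u\rangle,\qquad uv\beta=\langle\sigma u,\sigma v\rangle,\qquad uv\gamma=\langle\varepsilon\sigma u,\sigma v\rangle .
\end{equation}

\subsection{Height at least four}

\begin{proof}[Proof of Theorem~\ref{main} for $c\ge4$]
\textbf{1. Two Gorenstein ideals.}
Corollary~\ref{rankone}, applied to $H$ and a $d_1$-base, gives a Gorenstein ideal $P$ with
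\[
P+(d_1)=\fp .
\]
Next let $(K,F)$ be a $d_2$-base with $d_1\in K$. Put $T=F+\gamma$ and $Q=\ann T$. Corollary~\ref{rankone}, applied to the surjection $\varepsilon\pi$ onto $\varepsilon G$, shows that $Q$ is Gorenstein. Together with \eqref{base}, it gives
\[
Q+(d_2)=\fr,\qquad Z[Q]=ST,\qquad Z[K^\flat]=Sd_2T .
\]
Note that $d_1$ kills $\lambda$, $\beta$ and $T$.

\smallskip\noindent\textbf{2. A form of rank three.}
We claim that
\[
b=\begin{pmatrix}0&\lambda&0\\ \lambda&\beta&T\\ 0&T&0\end{pmatrix}
\qquad\text{links}\qquad U=I\oplus\fp\oplus S\quad\text{and}\quad U'=S\oplus Q\oplus K^\flat .
\]
For $u=(u_0,u_1,u_2)\in U$ and $v=(v_0,v_1,v_2)\in U'$,
\[
b(u,v)=u_0v_1\lambda+u_1v_0\lambda+u_1v_1\beta+u_1v_2T+u_2v_1T .
\]
Using \eqref{gram} and Step~1, the five terms vanish for the following reasons, in order:
\begin{itemize}
\item $u_0g=0$;
\item $\sigma u_1\in\varepsilon G$ and $g\in\ker\varepsilon$;
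\item $\sigma u_1\in\varepsilon G$ and $\sigma v_1\in\ker\varepsilon$;
\item $u_1\in\fr$, so $u_1T\in Sd_2T=Z[K^\flat]$;
\item $v_1T=0$.
\end{itemize}

\smallskip\noindent\textbf{3. Surjectivity.}
We have $(S^3/U')^\vee=0\oplus ST\oplus Sd_2T$. The element $(0,0,1)\in U$ maps to $(0,T,0)$, and $(0,d_2,0)\in U$ maps to $(0,0,d_2T)$. So $U\to(S^3/U')^\vee$ is surjective.

For the other map, note that $S^3/U=S^2/(I\oplus\fp)$. The surjection
\[
\rho:S\oplus\fq\to G,\qquad \rho(u_0,u_1)=u_0g+\sigma u_1,
\]
identifies $(S\oplus\fq)/(I\oplus\fp)$ with $G/\varepsilon G$. Dualizing gives an exact sequence
\[
0\to Z[\fq]\to(S^3/U)^\vee\to(G/\varepsilon G)^\vee\to0 ,
\]
and the form on $G$ identifies the last term with $\ker\varepsilon$. By \eqref{gram}, an element $(v_0,v_1,0)\in U'$ maps to $\rho(v_0,v_1)$ there. These images fill
\[
Sg+\sigma(Q)=Sg+\sigma(\fr)=\ker\varepsilon .
\]
An element $(0,0,v_2)$ with $v_2\in K^\flat\cap d_2S$ maps to $v_2T=v_2F\in Z[\fq]$. By \eqref{base}, these images fill $Z[\fq]$. This proves the claim.

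\smallskip\noindent\textbf{4. The chain of ideals.}
The module $S^3/U'=S/Q\oplus S/K^\flat$ is symmetric. By Lemma~\ref{links}(b), the diagonal form with entries $0,T,d_2T$ links $U'$ and $S^3$. Hence $U\sim U'\sim S^3$.

Choose a nonzerodivisor $z_0\in P\cap I$ and put $z=d_1z_0$. The ideal $P\cap\m I\cap\ann\{\lambda,\beta,T\}$ has height $c$. So it contains elements $y_1,\dots,y_{c-1}$ such that $z,y_1,\dots,y_{c-1}$ is a regular sequence. Then $C=(d_1,y_1,\dots,y_{c-1})$ is a complete intersection that kills both forms. Since $3\le c-1$, Corollary~\ref{reduce} gives two links between $C$ and
\[
J=d_1I+y_1\fp+(y_2,\dots,y_{c-1})=d_1I+y_1P+(y_2,\dots,y_{c-1}).
\]
The second equality holds because $\fp=P+(d_1)$ and $y_1\in I$. Corollary~\ref{start}, with $t=d_1$, gives two links between $I$ and $J$. Therefore $\ell(I)\le4$.
\end{proof}

\subsection{Height three}
Here Corollary~\ref{reduce} allows only rank two, and our chain is two links longer.

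\begin{proof}[Proof of Theorem~\ref{main} for $c=3$]
Let $(K,F)$ be a $d_1$-base. We construct four links in $S^2$:
\begin{equation}\label{chain}
I\oplus K^\flat\ \sim\ I\oplus\fp\ \sim\ S\oplus(\fr\cap K^\flat)\ \sim\ S\oplus K^\flat\ \sim\ S^2 .
\end{equation}

\noindent\textbf{1. The first two links.}
Regard $\pi$ and $\pi'$ as maps on $S^q$. In $L=S\oplus S^q$ consider
\[
U_0=I\oplus S^q,\qquad U_1=I\oplus\pi^{-1}(\varepsilon G),\qquad U_2=S\oplus\ker(\varepsilon\pi).
\]
Under the surjection $L\to G$ given by $(s,u)\mapsto sg+\pi u$, the submodules $U_1$ and $U_2$ are the preimages of $\varepsilon G$ and $(\varepsilon G)^\perp$. Under the surjection
\[
L\to(A\oplus A^\vee)\oplus H,\qquad(s,u)\mapsto(\bar s,\,\pi'u,\,\overline{\pi u}),
\]
the submodules $U_1$ and $U_0$ are the preimages of $A^\vee$ and $(A^\vee)^\perp=A^\vee\oplus H$. By Lemma~\ref{links}(b), $U_1\sim U_0$ and $U_1\sim U_2$, by forms that $\fa$ kills. Apply Theorem~\ref{insert} to both links, with $L_0=S$ and $U=U_1$. This gives the first two links of \eqref{chain}.

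\smallskip\noindent\textbf{2. The last two links.}
Consider the form
\[
\begin{pmatrix}0&d_1F\\ d_1F&\gamma\end{pmatrix}.
\]
It makes $S\oplus(\fr\cap K^\flat)$ and $S\oplus K^\flat$ orthogonal, by \eqref{gram} and because $K^\flat d_1F=0$. Both submodules contain $(1,0)$, which maps to the generator $d_1F$ of $Z[K^\flat]$. This proves one of the two surjectivity conditions.

For the other, $\varepsilon\sigma$ identifies $K^\flat/(\fr\cap K^\flat)$ with $\varepsilon G$. So there is an exact sequence
\[
0\to Z[K^\flat]\to Z[\fr\cap K^\flat]\to(\varepsilon G)^\vee\to0 .
\]
An element $(0,v)$ with $v\in K^\flat$ maps to $\langle\,\cdot\,,\sigma v\rangle$ in the last term. These images fill $(\varepsilon G)^\vee$ by Lemma~\ref{image}. This gives the third link. The fourth follows from Lemma~\ref{links}(b), since $S/K^\flat$ is symmetric.

\smallskip\noindent\textbf{3. The chain of ideals.}
Choose a regular sequence $t,y_1,y_2$ in $K^\flat\cap\m I$ that kills the four forms. By Corollary~\ref{reduce}, four links join $J=tI+y_1K^\flat+(y_2)$ to $(t,y_1,y_2)$. By Corollary~\ref{start}, with $P=K^\flat$ and $z=t^2$, two links join $I$ to $J$. Therefore $\ell(I)\le6$.
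\end{proof}

\section{Applications}

Let $S$ be regular. The Chow group $\CH^i(S)$ is the group of cycles of codimension $i$, modulo the cycles of the modules $S/(\fq,f)$, where $\fq$ is a prime of height $i-1$ and $f\in\m\setminus\fq$. Claborn and Fossum \cite{CF} asked whether $\CH^i(S)=0$ for all $i>0$. This is known when $S$ contains a field \cite{Qu,Pa}. It is also known when $S$ has mixed characteristic $(0,p)$ and is unramified, that is, $p\notin\m^2$ \cite{GL,Sk}.

\begin{thm}\label{appl}
Let $I$ be a Cohen--Macaulay ideal of height $c\ge3$ in a Gorenstein local ring $S$. Assume one of the following:
\begin{enumerate}
\item[(a)] $I$ is $\m$-primary;
\item[(b)] $S$ is regular and $\CH^i(S)=0$ for all $i>0$, which holds if $S$ contains a field or is unramified;
\item[(c)] $S$ is regular and excellent, and $\dim S/I=1$.
\end{enumerate}
Then $\ell(I)\le4$ if $c\ge4$, and $\ell(I)\le6$ if $c=3$.
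\end{thm}

\begin{proof}
By Theorem~\ref{main}, it suffices to show that $\KK^c(S)=0$. Let $\cG^i$ be the Grothendieck group of finitely generated modules whose annihilator has height at least $i$. Such a module, for $i=c$, is killed by a complete intersection $\fa$, and its high syzygies over $S/\fa$ lie in $\cC$. By the resolution theorem \cite[\S4]{Qu}, $K_0(\cC)\cong\cG^c$. So we must show that symmetric modules generate $\cG^c$.

(a) The group $\cG^c$ is generated by the symmetric module $k$.

(b) We show that $\cG^i$ is generated by quotients of $S$ by complete intersections of height $i$. This consequence of the hypothesis is well known (compare \cite{CF,GL}), and we include the argument.

Suppose that $i\ge1$ and that $\cG^{i+1}\to\cG^i$ is zero, as it is for $i=\dim S$. Since $\CH^i(S)=0$, the group $\cG^i$ is then generated by the classes $[S/(\fq,f)]$, and these vanish in $\cG^{i-1}$. By descending induction, all maps $\cG^{i+1}\to\cG^i$ are zero and every $\cG^i$ with $i\ge1$ has these generators. Also $\cG^0$ is generated by $[S]$.

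We now use ascending induction on $i$. Fix $\fq$ and $f$. In $\cG^{i-1}$ we can write $[S/\fq]=\sum_j\pm[S/\fa_j]$ with complete intersections $\fa_j$ of height $i-1$. This equality follows from finitely many exact sequences. Let $\fq,\fq_1,\dots,\fq_s$ be the distinct primes of height $i-1$ in the supports of the modules involved.

If $h\in\m$ avoids these primes, then $M\mapsto[M/hM]-[0:_Mh]$ takes those modules to $\cG^i$ and is additive. Hence
\[
[S/(\fq,h)]=\sum_j\pm[S/(\fa_j,h)],
\]
and each $(\fa_j,h)$ is a complete intersection of height $i$. Choose $u\in\m\cap\fq_1\cap\dots\cap\fq_s$ outside $\fq$, and $v\in\fq$ outside $\fq_1,\dots,\fq_s$. Both $uf+v$ and $u+v$ are permissible choices of $h$, and
\[
[S/(\fq,f)]=[S/(\fq,uf+v)]-[S/(\fq,u+v)].
\]
This completes the induction.

(c) The group $\cG^c$ is generated by $k$ and by the one-dimensional domains $S/\fp$. We have $[k]=0$, because $S$ has a discrete valuation ring as a quotient. The normalization $V$ of $S/\fp$ is finite over $S$, so $[S/\fp]=[V]$. Now $V$ is a semilocal Dedekind domain, hence a principal ideal domain, and $V^\vee$ is torsion-free of rank one over it. If $\tau$ generates $V^\vee$, then the form $(a,a')\mapsto\tau(aa')$ makes $V$ symmetric.
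\end{proof}

\section{Ideals that need three links}

We use one case of the theorem of Eakin and Sathaye \cite{ES}. If $(R,\mathfrak n)$ is a Noetherian local ring with infinite residue field and $\mathfrak n^d$ is generated by at most $d$ elements, then $\mathfrak n^d=x\mathfrak n^{d-1}$ for some $x\in\mathfrak n$.

\begin{thm}\label{lower}
Let $(S,\m)$ be a regular local ring of dimension $c\ge3$. Then $\ell(\m^d)\ge3$ for all $d\ge c+2$.
\end{thm}

\begin{proof}
Suppose that $\ell(\m^d)\le2$. The ideal $\m^d$ is not Gorenstein, so at least one link is needed. Let $K$ be the first linking ideal. If there is only one link, then $\m^d/K$ is cyclic by \eqref{canon}. If a second link by $K'$ leads to a complete intersection $C$, then $\m^d/K\cong C/K'$, again by \eqref{canon}. In both cases $M=\m^d/K$ is generated by $c$ elements.

After a flat extension we may assume that $k$ is infinite. Put $R=S/K$. By the Eakin--Sathaye theorem, $M=x\m^{d-1}R$ for some $x\in\m$. Since $M\ne0$, Nakayama's lemma gives $x\notin\m^2$. Choose $y$ so that $x,y$ is part of a regular system of parameters, and write $H_i$ for Koszul homology with respect to $x,y$.

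We have $xM=\m M$, so $M/xM$ and $0:_Mx$ have length at most $c$. The Koszul Euler characteristic of a module of finite length is zero, and hence
\[
\len H_1(M)=\len H_0(M)+\len H_2(M)\le2c .
\]
Since $R$ is Gorenstein and $M\subseteq xR$,
\[
\len H_2(R)=\len R/(x,y)R=\len S/(\m^d+(x,y))=\binom{d+c-3}{c-2}.
\]
On the other hand, $H_2(S/\m^d)$ contains $\m^{d-1}/\m^d$, which has length $\binom{d+c-2}{c-1}$. The exact sequence $H_2(R)\to H_2(S/\m^d)\to H_1(M)$ now gives
\[
2c\ \ge\ \binom{d+c-3}{c-1}\ \ge\ \binom{2c-1}{c-1}\ \ge\ (2c-1)(c-1).
\]
This is false for $c\ge3$.
\end{proof}

\section{Further Questions}

Among the rings of Theorem~\ref{appl}(b), the largest value of $\ell(I)$ in a fixed height $c\ge4$ is either three or four. In height three it lies between three and six.

\begin{question}
Is there a Cohen--Macaulay ideal of height at least four with $\ell(I)=4$? Do four links always suffice for glicci ideals of height three?
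\end{question}

\begin{question}
Do the bounds of Theorem~\ref{main} hold for homogeneous links in a polynomial ring?
\end{question}

\begin{question}
Is $\KK^c(S)=0$ for every ramified regular local ring $S$? This would follow from the vanishing of the Chow groups, and it would settle Conjecture~\ref{conj} in full, with the same bounds.
\end{question}

\begin{thebibliography}{KMMNP}

\bibitem[AAM]{AAM} H. Ananthnarayan, L. L. Avramov and W. F. Moore, \emph{Connected sums of Gorenstein local rings}, J. Reine Angew. Math. 667 (2012).

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem[CDH]{CDH} M. Casanellas, E. Drozd and R. Hartshorne, \emph{Gorenstein liaison and ACM sheaves}, J. Reine Angew. Math. 584 (2005).

\bibitem[CF]{CF} L. Claborn and R. Fossum, \emph{Generalizations of the notion of class group}, Illinois J. Math. 12 (1968).

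\bibitem[ES]{ES} P. Eakin and A. Sathaye, \emph{Prestable ideals}, J. Algebra 41 (1976).

\bibitem[GL]{GL} H. Gillet and M. Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra 46 (1987).

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966).

\bibitem[He]{He} A. Heller, \emph{Some exact sequences in algebraic $K$-theory}, Topology 3 (1965).

\bibitem[HU]{HU} C. Huneke and B. Ulrich, \emph{Liaison of monomial ideals}, Bull. Lond. Math. Soc. 39 (2007).

\bibitem[KMMNP]{KMMNP} J. O. Kleppe, J. Migliore, R. M. Mir\'o-Roig, U. Nagel and C. Peterson, \emph{Gorenstein liaison, complete intersection liaison invariants and unobstructedness}, Mem. Amer. Math. Soc. 154 (2001).

\bibitem[MN]{MN} J. Migliore and U. Nagel, \emph{Glicci ideals}, Compos. Math. 149 (2013).

\bibitem[Na]{Na} U. Nagel, \emph{Liaison classes of modules}, J. Algebra 284 (2005).

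\bibitem[Pa]{Pa} I. Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Proc. Steklov Inst. Math. 241 (2003).

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. 26 (1974).

\bibitem[Qu]{Qu} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Sch]{Sch} P. Schenzel, \emph{Notes on liaison and duality}, J. Math. Kyoto Univ. 22 (1982).

\bibitem[Sk]{Sk} C. Skalit, \emph{Regular morphisms and Gersten's conjecture}, arXiv:1710.00303.

\bibitem[So]{So} S. Somasundaram, \emph{Gorenstein linkage of ideals and doubly layered filtrations of MCM modules}, arXiv:2611.21901.

\end{thebibliography}
\end{document}
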